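\documentclass[12pt]{article}
\usepackage[a4paper,total={6in,9in}]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\OO}{\mathbb O}
\newcommand{\F}{\mathbb F}
\newcommand{\mf}{\mathfrak}
\newcommand{\g}{\mathfrak g}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\cusp}{\mathrm{cusp}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ind}{Ind}
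\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\ad}{ad}

\title{The local character expansion below the wavefront set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a reductive $p$-adic group of large residual characteristic.
We compute every nilpotent orbital integral of $G$ on every function inflated from the
reductive quotient of a parahoric. The answer is an orthogonalisation formula in the style of
the Lusztig--Shoji algorithm, and it involves only finite reductive groups and the geometry of
one chamber. It gives all the coefficients of the local character expansion of a depth-$0$
representation in terms of its parahoric restrictions. In the final section we also treat
representations of positive depth and Shalika germs of unramified elements, and we show that
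for split groups the volumes of nilpotent orbits are rational functions of $q$ determined by
the Springer correspondence.
\end{abstract}

\tableofcontents

\section*{Introduction}

Let $k$ be a $p$-adic field whose residue field $\F_q$ has large characteristic. Let $G$ be the
group of $k$-points of a connected reductive group over $k$, and let $\g$ be its Lie algebra.
Near the identity, the character of an irreducible smooth representation $\pi$ of $G$ is given by
the Harish-Chandra--Howe expansion \cite{HC}
\begin{equation}\label{eq:lce}
\Theta_\pi(\exp Y)=\sum_{\OO\in\cN_o(k)}c_\OO(\pi)\,\hat\mu_\OO(Y).
\end{equation}
Here $\cN_o(k)$ is the set of nilpotent orbits in $\g$ and $\mu_\OO$ is the invariant measure on
$\OO$. The maximal orbits with $c_\OO(\pi)\neq0$ form the wavefront set of $\pi$.

A good deal is known about the top of this expansion. M\oe glin and Waldspurger \cite{MW} identified
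the leading coefficients with dimensions of degenerate Whittaker spaces. Building on \cite{BM},
Okada \cite{Ok} expressed the wavefront set of a depth-$0$ representation, over a maximal unramified
extension $K$ of $k$, through its parahoric restrictions, and computed the geometric wavefront set of
the spherical Arthur representations. Later work relates wavefront sets to Langlands
parameters, see for instance \cite{CMO,AC}.

The lower terms are needed as soon as one asks for the character itself, or for the exact number of
vectors fixed by a congruence subgroup. Much less is known about them. The coefficient of the zero
orbit is governed by formal degrees \cite{HC,Re,CO}. For $GL_n$ every orbit is Richardson, and this
makes a complete theory possible \cite{Ho,Mu,Gu}. There are calculations in small rank \cite{As,BM}.
For classical groups Waldspurger \cite{Wa01} compared the $\mu_\OO$ with generalised Green functions
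up to terms of other degrees. There is also a general descent procedure along the Moy--Prasad
filtration, which leaves one with point counts on varieties attached to graded Lie algebras
\cite{Ts}. We know of no formula for the lower terms that applies to a general group.

The difficulty is concentrated in one finite matrix. For a face $c$ of the Bruhat--Tits building let
$\mf l_c=\mf p_c/\mf u_c$ be the reductive quotient of the parahoric subalgebra. For a nilpotent
element $x=X+\mf u_c$ of $\mf l_c$ put
\[
[\mu_\OO]_c(x)=\frac{\mu_\OO(X+\mf u_c)}{\vol(\mf u_c)}.
\]
By the work of Barbasch--Moy, Waldspurger and DeBacker \cite{BM,Wa01,DeBh,DeBp}, the $c_\OO(\pi)$
solve a triangular linear system whose entries are these numbers. The diagonal of the system is easy
to find. Each pair $(c,x)$ lifts to an orbit $\cL_c(x)\in\cN_o(k)$, and
\begin{equation}\label{eq:lead}
[\mu_\OO]_c(x)=
\begin{cases}
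q^{\frac12\dim\mf l_c^x}&\text{if }\cL_c(x)=\OO,\\
0&\text{if }\cL_c(x)\neq\OO\text{ and }\dim\cL_c(x)\ge\dim\OO,
\end{cases}
\end{equation}
where $\mf l_c^x$ is the centraliser of $x$. The remaining entries are $p$-adic volumes of $\OO$ near
the singular points of its closure. They do not affect the wavefront set, but all the lower terms
depend on them. The purpose of this paper is to compute them.

Call a \emph{family} a $G$-equivariant collection $\theta=(\theta_c)$ of functions on the nilpotent
cones of the $\mf l_c$ which is compatible with Harish-Chandra restriction. Families form a
finite-dimensional vector space, and $[\mu_\OO]$ is an example. Let $\theta_c^{\cusp}$ be the
component of $\theta_c$ orthogonal to all properly induced functions. Fix a chamber $c_0$ and set
\begin{equation}\label{eq:energy}
E_j(\theta)=\sum_{c\subseteq\bar c_0,\ \dim c=j}\frac{\vol(c)}{|L_c|}\sum_x|\theta_c^{\cusp}(x)|^2 .
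\end{equation}
Here $L_c$ is the finite reductive group at $c$, and $\vol(c)$ is the Euclidean volume of $c$ in the
reduced building, a vertex having volume $1$. Our main result says that $[\mu_\OO]$ is the least
cuspidal family with the right leading terms.

\begin{theorem}[Theorem \ref{thm:main}]\label{thm:A}
Among all families that satisfy \eqref{eq:lead}, the family $[\mu_\OO]$ is the unique one for which
the sequence $(E_0,E_1,E_2,\dots)$ is lexicographically smallest. It is also the limit, as $t\to0^+$,
of the family satisfying \eqref{eq:lead} that minimises $\sum_jt^jE_j$.
\end{theorem}

Thus the nilpotent orbital integrals are obtained by Gram--Schmidt orthogonalisation, and no
$p$-adic integral remains to be evaluated. The input is the Harish-Chandra theory of nilpotently
supported functions on finite Lie algebras, which is described by Lusztig's generalised Green
functions. For characters the consequence is the following.

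\begin{theorem}[Theorem \ref{thm:coeff}]
Choose a pair $(c',x')$ lifting to each orbit $\OO'$, and let $\mathsf A$ be the matrix
$\mathsf A_{\OO',\OO}=[\mu_\OO]_{c'}(x')$ computed by Theorem \ref{thm:A}. If $\pi$ has depth $0$, then for every
$\OO\in\cN_o(k)$
\[
c_\OO(\pi)=\sum_{\OO'}(\mathsf A^{-1})_{\OO,\OO'}\,(\cF^{-1}\theta_{\pi,c'})(x').
\]
Here $\theta_{\pi,c}$ is the character of the parahoric restriction of $\pi$ on the unipotent elements of $L_c$,
and $\cF$ is the finite Fourier transform followed by restriction to the nilpotent cone.
\end{theorem}

The same matrix gives the coefficients of a representation of any depth, provided one knows the multiplicities in it of
finitely many characters of Moy--Prasad subgroups. It also gives the Shalika germs of every
regular element of an unramified torus (Proposition \ref{prop:shalika}). A less expected consequence is a
constraint on the \emph{smallest} orbits in \eqref{eq:lce}.

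\begin{theorem}[Theorem \ref{thm:jacquet}]
Let $\pi$ have depth $0$ and let $MN$ be a parabolic subgroup. If every orbit in the expansion of
$\pi$ has dimension at least $m$, then every orbit in the expansion of the Jacquet module $\pi_N$ has
dimension at least $m-2\dim N$.
\end{theorem}

For split groups, the part of the answer spanned by ordinary Green functions can be written entirely
in terms of Weyl groups. It is naturally indexed by the unramified nilpotent orbits of \cite{Ok}.

\begin{theorem}[Theorem \ref{thm:split}]
Let $G$ be split and let $\OO$ be a nilpotent orbit over $K$. For every face $c$, the volume of
$\OO\cap\mf p_c$ is a rational function of $q$. It is computed by linear algebra from the character
tables and Springer correspondences of the finite parabolic subgroups of the affine Weyl group.
\end{theorem}

For $GL_n$ the orthogonalisation is a degenerate case of the one defining Macdonald polynomials, and
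it returns Howe's formula \cite{Ho}. The appearance of Macdonald polynomials in the orbital integrals
of $GL_n$, found by Mellit \cite{Me} and by Kivinen and Tsai \cite{KT}, suggested the shape of Theorem
\ref{thm:A}. The first of the forms $E_j$ is an elliptic pairing of the kind that occurs in the formal degree
formulas of \cite{Re,CO}. Families, their decomposition by Levi subgroups and the distributions attached to
cuspidal functions come from Waldspurger's work \cite{Wa01,Wa21}.

Here is the idea of the proof. Nilpotent distributions are graded by the dimension of the orbit. The
span of the small orbits is visible on families, since it is a support condition. What must be found
is the span of the large orbits. By a formula of Arthur and Waldspurger, the distribution attached to
a cuspidal family is given by weighted orbital integrals. These are not invariant: they depend on a
base point in the building. We show that for a function inflated from a face $c$ they do not change
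when the base point moves in $\bar c$. Therefore, on such functions, they obey all the linear
relations that invariant distributions obey. This lets us trade a cuspidal function for functions whose
supports meet only large orbits, and the degrees of homogeneity can then be read off.

Section 1 sets up families. Section 2 studies weighted orbital integrals and proves the main
theorem. Section 3 contains the applications and an example.

\section{Families of Nilpotent Functions}

\paragraph{Basic Notation}
Let $\mf o$ be the ring of integers of $k$ and $\varpi$ a uniformiser. We assume that $p$ is large
enough for three things: the results of \cite{DeBh,DeBp} apply to $G$ and to the centralisers of tori in $G$; the
results of \cite{Lu92} apply to the reductive quotients of their parahoric subgroups; and the
exponential converges on topologically nilpotent elements. We do not assume that $G$ splits over $K$.

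Fix a character $\chi$ of $k$ with conductor $\varpi\mf o$. Fix an invariant symmetric form $B$ on $\g$
such that $\mf p_c$ and $\mf u_c$ are dual lattices under $\chi\circ B$ for all $c$. We give $\g$ the self-dual
measure, and each nilpotent orbit the measure $\mu_\OO$ that is self-dual for the Kirillov--Kostant form, as in
\cite{MW}. Measures on groups are matched with those on their Lie algebras by $\exp$. We write
$({}^gf)(X)=f(g^{-1}Xg)$, and $D$ for the Weyl discriminant.

Put $d(\OO)=\frac12(\dim G-\rk G-\dim\OO)$. This is a non-negative integer, and large orbits have
small $d$. Let $\cJ$ be the span of the $\mu_\OO$. Let $\cJ^{\le d}$ and $\cJ^{>d}$ be the spans of
those with $d(\OO)\le d$ and $d(\OO)>d$. If $(\delta f)(X)=q^{\rk G-\dim G}f(\varpi^2X)$, then
\begin{equation}\label{eq:homog}
\mu_\OO(\delta f)=q^{-2d(\OO)}\mu_\OO(f),\qquad
(|D|^{\frac12}\hat\mu_\OO)(\varpi^2X)=q^{-2d(\OO)}(|D|^{\frac12}\hat\mu_\OO)(X).
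\end{equation}
Each $\hat\mu_\OO$ is a locally integrable function, locally constant on the regular semisimple set \cite{HC}.

A Levi subgroup $M$ is a Levi factor of a parabolic $k$-subgroup. Let $A_M$ be its maximal
split central torus, $\mf a_M=X_*(A_M)\otimes\mathbb R$, $a_M=\dim\mf a_M$ and $W_M=N_G(M)/M$. For a
parabolic subgroup $Q=MN$ and $f\in C_c^\infty(\g)$ put
\[
f_Q(Y)=\int_{\mf n}f(Y+Z)\,dZ,\qquad Y\in\mf m .
\]
Objects attached to $M$ in place of $G$ carry an index $M$.

\paragraph{Buildings and Parahorics}
Let $\cB$ be the enlarged building of $G$ with an invariant Euclidean metric. For a face $c$ let $P_c$
be the parahoric subgroup, $U_c$ its pro-unipotent radical and $L_c=P_c/U_c$. The dimension of $c$ is
the split rank of the centre of $L_c$, so the minimal faces have dimension $a_G$. For a function
$\varphi$ on $\mf l_c$ let $\tilde\varphi$ be its inflation to $\mf p_c$, extended by zero to $\g$.

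Let $Q=MN$ be parabolic and let $\cB_M\subseteq\cB$ be the building of $M$. We use the following
standard facts \cite{KP,MP}.
\begin{enumerate}
\item The $N$-orbit of $y\in\cB$ meets $\cB_M$ in exactly one point $\rho_Q(y)$. On a closed face,
$\rho_Q$ is given by a single element of $N$.
\item If $c\subseteq\cB_M$, then $P_c^M=P_c\cap M$ is a parahoric subgroup of $M$ and
$P_c\cap Q=P_c^M(P_c\cap N)$. The image of $P_c\cap Q$ in $L_c$ is a parabolic subgroup with Levi factor
$L_c^M$. The same holds for Lie algebras.
\item The set $\Sigma(M,c)=M\backslash\{w\in G:wc\subseteq\cB_M\}/P_c$ maps bijectively onto
$Q\backslash G/P_c$.
\end{enumerate}
If $F$ is right invariant under a compact open subgroup $C$, then
\begin{equation}\label{eq:iwasawa}
\int_GF(g)\,dg=\sum_{w\in Q\backslash G/C}\frac{\vol(C)}{\vol(Q\cap wCw^{-1})}\int_M\int_NF(mnw)\,dn\,dm .
\end{equation}

\paragraph{Homogeneity}
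Let $\g_{y,r}$ be the Moy--Prasad lattices, $\g_r=\bigcup_y\g_{y,r}$, and
$\cD_r=\sum_yC_c(\g/\g_{y,r})$. The Fourier transform of a test function supported in $\g_{0+}$ lies in $\cD_0$.

\begin{theorem}[{Waldspurger, DeBacker \cite[\S2.1 and Theorem 3.5.2]{DeBh}}]\label{thm:hom}
An invariant distribution supported in $\g_r$ agrees on $\cD_r$ with a unique element of $\cJ$. If
$\pi$ has depth $\rho$, then \eqref{eq:lce} holds on $\g_{\rho+}$.
\end{theorem}

\subsection{Functions on Finite Lie Algebras}

\paragraph{Harish-Chandra Theory}
Let $\cC_c$ be the space of $L_c$-invariant functions on $\mf l_c$ supported on nilpotent elements,
with the bilinear form $(\varphi,\psi)=|L_c|^{-1}\sum_x\varphi(x)\psi(x)$. Harish-Chandra restriction
$\Res$ averages a function over the cosets of the nilradical in a parabolic subalgebra, and $\Ind$ is
its adjoint. Through $\exp$ these are the usual operations on unipotently supported class functions.
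In particular they satisfy the Mackey formula, and \emph{they depend only on the Levi factor, not on
the parabolic}.

A function is \emph{cuspidal} if all its proper restrictions vanish. Let $\cC_c^{(j)}$ be the span of
the functions induced from cuspidal functions on Levi subgroups of $L_c$ whose centre has split rank $j$. We call $j$ the
\emph{level}. By the Mackey formula $\cC_c=\bigoplus_{j\ge\dim c}\cC_c^{(j)}$, the sum is orthogonal, and
$\Res$ and $\Ind$ preserve levels. The component of $\varphi$ of level $\dim c$ is $\varphi^{\cusp}$.

If $c\subseteq\cB_M$ and $\varphi\in\cC_c$, then fact 2 gives
\begin{equation}\label{eq:const}
(\tilde\varphi)_Q=\vol(P_c\cap N)\cdot\widetilde{\Res\varphi},
\end{equation}
where the restriction is to $\mf l_c^M$.

\paragraph{Fourier Transforms}
Put $\hat\varphi(x)=|\mf l_c|^{-1/2}\sum_y\chi(B(x,y))\varphi(y)$, and let $\cF\varphi\in\cC_c$ be the
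restriction of $\hat\varphi$ to the nilpotent cone. The operator $\cF$ is self-adjoint and commutes with
$\Res$, hence also with $\Ind$.

\begin{proposition}[{Lusztig \cite[\S24]{Lu86}, \cite[\S\S6--8]{Lu92}; see also \cite{DLM}}]\label{prop:lusztig}
The space $\cC_c$ is a direct sum of blocks, one for each series of the generalised Springer
correspondence that is defined over $\F_q$. Each block is graded by level and is stable under multiplication by the characteristic
function of a geometric orbit. On each block $\cF$ is a non-zero multiple of Alvis--Curtis duality. In
other words it acts on level $j$ by $(-1)^j\zeta$, where $\zeta\neq0$ depends only on the block.
\end{proposition}

\subsection{Families and Nilpotent Distributions}

\paragraph{The Space of Families}
Let $\cU$ be the space of collections $\theta=(\theta_c)_{c\subseteq\cB}$ with $\theta_c\in\cC_c$ such that
\[
\theta_{gc}={}^g\theta_c\quad(g\in G),\qquad \theta_c=\Res\theta_{c'}\quad(c'\subseteq\bar c).
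\]
It is graded by level, $\cU=\bigoplus_{j\ge a_G}\cU^{(j)}$, and $\cF$ acts on it invertibly. A family of
level $j$ is determined by its values on the faces of dimension $j$.

An invariant distribution $\mu$ defines a family by $[\mu]_c(x)=\mu(X+\mf u_c)/\vol(\mf u_c)$, where
$x=X+\mf u_c$ is nilpotent. For $\mu\in\cJ$ and $\varphi\in\cC_c$ we have
\begin{equation}\label{eq:pair}
\mu(\tilde\varphi)=\vol(P_c)\,([\mu]_c,\varphi),\qquad[\hat\mu]=\cF[\mu].
\end{equation}
The second formula holds because $\mu$ gives no mass to a non-nilpotent coset.

\begin{lemma}\label{lem:assoc}
If two faces $c,c'$ of an apartment span the same affine subspace, then $\theta_c=\theta_{c'}$ under
the canonical identification of $\mf l_c$ with $\mf l_{c'}$, for every $\theta\in\cU$.
\end{lemma}
\begin{proof}
Joining the faces by a generic segment, we may assume that they share a face $z$ of codimension one.
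Then $\theta_c$ and $\theta_{c'}$ are the restrictions of $\theta_z$ along two parabolic subalgebras with a
common Levi factor.
\end{proof}

\paragraph{The Lifting Map}
Let $x\in\mf l_c$ be nilpotent. Complete it to an $\mf{sl}_2$-triple, lift the triple to $\mf p_c$, and let
$X$ be the lift of $x$. Then $\cL_c(x)=G\cdot X$. Its dimension depends only on the geometric orbit of $x$.
We need three results from \cite[\S5]{DeBp}.
\begin{enumerate}
\item[(a)] Every nilpotent orbit other than $\cL_c(x)$ that meets $X+\mf u_c$ has larger dimension.
\item[(b)] $\cL_c(x)\cap(X+\mf u_c)=U_c\cdot X$.
\item[(c)] Call $(c,x)$ distinguished if $x$ lies in no Levi factor of a proper parabolic subalgebra of
$\mf l_c$. Every orbit is the lift of a distinguished pair. This pair is unique up to $G$-conjugacy and
the identifications in Lemma \ref{lem:assoc}.
\end{enumerate}
For each $\OO$ we fix a distinguished pair $(c_\OO,x_\OO)$ lifting to it. Let $f_\OO$ be the characteristic
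function of the coset $x_\OO\subset\g$.

\begin{lemma}
Formula \eqref{eq:lead} holds.
\end{lemma}
\begin{proof}
The vanishing follows from (a). Suppose $\cL_c(x)=\OO$, and let $\Lambda\supseteq\Lambda_+$ be the images of
$\mf p_c\supseteq\mf u_c$ in $\g/\g^X$. By (b), $\mu_\OO(X+\mf u_c)=\vol(\Lambda_+)$. Both $\mf p_c$ and $\mf u_c$
are stable under the lifted triple. As $p$ is large, this gives $[X,\g]\cap\mf p_c=[X,\mf p_c]$, and likewise for
$\mf u_c$. Hence $\Lambda$ and $\Lambda_+$ are dual for the Kirillov--Kostant form, and
$\Lambda/\Lambda_+\cong[x,\mf l_c]$. So $\vol(\Lambda_+)=|[x,\mf l_c]|^{-1/2}$, while
$\vol(\mf u_c)=|\mf l_c|^{-1/2}$.
\end{proof}

Let $\cU^{>d}$ be the space of families with $\theta_c(x)=0$ whenever $d(\cL_c(x))\le d$.

\begin{proposition}\label{prop:iso}
The map $\mu\mapsto[\mu]$ is an isomorphism $\cJ\to\cU$, and it carries $\cJ^{>d}$ onto $\cU^{>d}$. The linear
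forms $\mu\mapsto\mu(f_\OO)$ with $d(\OO)\le d$ span the annihilator of $\cJ^{>d}$.
\end{proposition}
\begin{proof}
By \eqref{eq:lead} the matrix $(\mu_\OO(f_{\OO'}))$ is triangular for the ordering by dimension, with non-zero
diagonal. All the assertions follow if we show that a family $\theta$ vanishing at every $(c_\OO,x_\OO)$ is zero.

By (c) and Lemma \ref{lem:assoc}, such a $\theta$ vanishes at every distinguished pair. We prove
$\theta_c(x)=0$ in general by downward induction, first on $\dim c$ and then on the dimension of the orbit of $x$. If
$(c,x)$ is not distinguished, then $x$ lies in a Levi factor of a proper parabolic subalgebra, with nilradical
$\mf v$ say. This parabolic corresponds to a face of larger dimension, so $\sum_{z\in\mf v}\theta_c(x+z)=0$.
Each $x+z$ is conjugate under $\exp\mf v$ to a point of the Slodowy slice at $x$. It is therefore either
conjugate to $x$ or in an orbit of larger dimension. So the sum is a positive multiple of $\theta_c(x)$.
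\end{proof}

\subsection{Passing to Levi Subgroups}

\paragraph{Induction and Restriction}
Let $Q=MN$ be parabolic. For $\nu\in\cJ_M$ put
\[
(i_M\nu)(f)=\int_{Q\backslash G}\nu\bigl(({}^gf)_Q\bigr)\,dg .
\]
This is an invariant distribution with nilpotent support, so it lies in $\cJ$. Since $(\delta f)_Q=\delta(f_Q)$,
formula \eqref{eq:homog} shows that
\begin{equation}\label{eq:inddeg}
i_M\cJ_M^{\le d}\subseteq\cJ^{\le d},\qquad i_M\cJ_M^{>d}\subseteq\cJ^{>d}.
\end{equation}
By \eqref{eq:iwasawa}, \eqref{eq:const} and \eqref{eq:pair} we have $[i_M\nu]=i_M[\nu]$, where for $\eta\in\cU_M$
\begin{equation}\label{eq:mackey}
(i_M\eta)_c=\sum_{w\in\Sigma(M,c)}{}^{w^{-1}}\bigl(\Ind\eta_{wc}\bigr).
\end{equation}
Here $\eta_{wc}$ is the value of $\eta$ on the face of $\cB_M$ containing $wc$. It follows that $i_M$
preserves levels and commutes with $\cF$.

In the other direction, let $b$ be a face of $\cB_M$ and choose a face $c$ of $\cB$ that is open in $b$. Then
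$L_b^M=L_c$, and we put $(r_M\theta)_b=\theta_c$. By Lemma \ref{lem:assoc} this does not depend on $c$. We obtain
a map $r_M:\cU\to\cU_M$ which preserves levels and is transitive in $M$.

\paragraph{The Inner Product}
Let $\cB^{(j)}$ be the union of the faces of dimension $j$, with its $j$-dimensional Euclidean measure. For $y$ in
a face $c$, let $n_G(y)$ be the index of $P_c$ in the stabiliser of $y$, and write $\theta_y=\theta_c$. Define
\[
\langle\theta,\theta'\rangle=\sum_j\int_{G\backslash\cB^{(j)}}
\bigl(\theta_y^{\cusp},\theta_y'^{\,\cusp}\bigr)\frac{dy}{n_G(y)} .
\]
Different levels are orthogonal, and the form is positive definite on real-valued families. The group
$\Stab(c_0)/P_{c_0}$ acts on $\bar c_0$ with quotient $G\backslash\cB$ and with stabilisers of order $n_G(y)$.
Hence $\langle\theta^{(j)},\overline{\theta^{(j)}}\rangle$ equals $E_j(\theta)$ up to a positive constant that does not
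depend on $j$ or $\theta$.

\begin{lemma}\label{lem:levi}
Let $\theta\in\cU^{(j)}$.
\begin{enumerate}
\item If $a_M=j$ and $\eta\in\cU_M$, then $\langle i_M\eta,\theta\rangle=\langle\eta,r_M\theta\rangle$.
\item $\theta=\sum_M|W_M|^{-1}\,i_Mr_M\theta$, where $M$ runs over the conjugacy classes of Levi subgroups with
$a_M=j$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $a_M=j$. Say that a face $c$ of dimension $j$ is \emph{adapted} to $M$ if it is an open subset of a
minimal face of $\cB_M$. For a face $c\subseteq\cB_M$ of dimension $j$ this is equivalent to $L_c^M=L_c$.

(1) Only faces $c$ of dimension $j$ contribute, and $\theta_c$ is cuspidal for these. By \eqref{eq:mackey},
$((i_M\eta)_c,\theta_c)$ is the sum of $(\eta_{wc},\theta_{wc})$ over those $w\in\Sigma(M,c)$ for which $wc$ is
adapted to $M$. Given $y\in c$ and $y'\in Gy\cap\cB_M$, the number of $w\in\Sigma(M,c)$ with $wy\in My'$ is
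$n_G(y)/n_M(y')$, by fact 2. So the integral over $G\backslash\cB^{(j)}$ unfolds to the integral over
$M\backslash\cB_M^{(j)}$.

(2) It is enough to compare the two sides at a face $c$ of dimension $j$. There
$(i_Mr_M\theta)_c=n\,\theta_c$, where $n$ counts the $w\in\Sigma(M,c)$ with $wc$ adapted to $M$.

An apartment containing $c$ determines a Levi subgroup to which $c$ is adapted, namely the centraliser of the
subtorus given by the direction of $c$. Every such Levi subgroup arises in this way. As $P_c$ is transitive on the
apartments containing $c$, these Levi subgroups form one $P_c$-conjugacy class. So $n=0$ unless $M$ is conjugate to
one of them. If $c$ is adapted to $M$, then $n=|M\backslash N_G(M)/(N_G(M)\cap P_c)|$. An element of $N_G(M)$
that fixes $c$ pointwise acts trivially on $\mf a_M$, and so lies in $M$. Hence $n=|W_M|$.
\end{proof}

\section{Weighted Orbital Integrals}

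\paragraph{Basic Notation}
Let $X\in\g$ be regular semisimple, let $T$ be its centraliser, and let $M$ be the centraliser of the split part of
$T$. Write $\cB_M$ as the product of the reduced building of $M$ and $\mf a_M$. For a parabolic subgroup $Q$ with
Levi factor $M$, let $H_Q(y)\in\mf a_M$ be the second coordinate of $\rho_Q(y)$. We choose its sign so that
$H_Q(my)=H_M(m)+H_Q(y)$, where $H_M:M\to\mf a_M$ is the usual homomorphism.

Let $R\supseteq Q$ be parabolic with Levi factor $M_R\supseteq M$. The projection $H_R(y)$ of $H_Q(y)$ to
$\mf a_{M_R}$ depends only on $R$. So $(H_Q(y))_Q$ is an orthogonal set in the sense of Arthur. The volume of the
convex hull of a positive orthogonal set extends to a polynomial function on the space of all orthogonal sets. Let
$v_M^G(y)$ be its value at $(H_Q(y))_Q$. This is an $M$-invariant function of $y$. Define
\[
J_M^G(X,f,y)=|D(X)|^{\frac12}\int_{T\backslash G}({}^gf)(X)\,v_M^G(gy)\,dg,\qquad f\in C_c^\infty(\g),\ y\in\cB .
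\]
When $y$ is a special point of $\cB$ lying in $\cB_M$, this is Arthur's weighted orbital integral. Directly from the
definition,
\begin{equation}\label{eq:equiv}
J_M^G(X,{}^gf,gy)=J_M^G(X,f,y),\qquad J_M^G(X,\delta f,y)=J_M^G(\varpi^2X,f,y).
\end{equation}

\subsection{Moving the Base Point}

\paragraph{The Variation Formula}
Let $s\mapsto y_s$ be a segment in the closure of a face $c$. Each $H_Q(gy_s)$ is affine in $s$, so $J_M^G(X,f,y_s)$ is a
polynomial in $s$ of degree at most $a_M$.

For a maximal parabolic subgroup $R\supseteq M$ let $e_R\in\mf a_{M_R}$ be the unit vector that is orthogonal to
$\mf a_G$ and positive for $R$. If $wc\subseteq\cB_{M_R}$, let $\epsilon_R(w)$ be the derivative in $s$ of the component of
$H_R(wy_s)$ along $e_R$. Let $\bar R$ be the opposite parabolic. Then $e_{\bar R}=-e_R$, and $H_{\bar R}=H_R$ on
$\cB_{M_R}$. Therefore
\begin{equation}\label{eq:opp}
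\epsilon_{\bar R}(w)=-\epsilon_R(w).
\end{equation}

\begin{lemma}\label{lem:var}
Let $C$ be an open subgroup of $P_c$ that fixes $f$. For each maximal parabolic subgroup $R\supseteq M$ choose
representatives $w$ of $R\backslash G/C$ with $wc\subseteq\cB_{M_R}$. Then
\[
\frac{d}{ds}J_M^G(X,f,y_s)=\sum_R\sum_w\frac{\epsilon_R(w)\vol(C)}{\vol(R\cap wCw^{-1})}\,
J_M^{M_R}\bigl(X,({}^wf)_R,wy_s\bigr).
\]
\end{lemma}
\begin{proof}
When the facets of a polytope move parallel to themselves, the derivative of its volume is the sum of the volumes of the
facets times their outward velocities. This identity is polynomial, so it holds for all orthogonal sets. The facets
are indexed by the $R$. Since $\rho_Q=\rho_{Q\cap M_R}\circ\rho_R$ for $Q\subseteq R$, we get
\[
\frac{d}{ds}v_M^G(gy_s)=\sum_Rv_M^{M_R}\bigl(\rho_R(gy_s)\bigr)\,\frac{d}{ds}\bigl(e_R\cdot H_R(gy_s)\bigr).
\]
The integral defining $J_M^G$ is a finite sum, so we may differentiate under it. Apply \eqref{eq:iwasawa} for
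$R=M_RN$ to the term indexed by $R$. At $g=mnw$ that term is $v_M^{M_R}(mwy_s)\,\epsilon_R(w)$, which does not
involve $n$. For $Y=m^{-1}Xm$ we have
\[
\int_N({}^wf)(n^{-1}Yn)\,dn=|\det(\ad X|_{\mf n})|^{-1}({}^wf)_R(Y).
\]
Finally $|D(X)|^{1/2}=|D_{M_R}(X)|^{1/2}\,|\det(\ad X|_{\mf n})|$.
\end{proof}

\paragraph{Invariance on Inflated Functions}
The next proposition is the main new observation.

\begin{proposition}\label{prop:inv}
There is a distribution $\nu_X\in\cJ$ with the following property. For every face $c$, every function $\varphi$ on
$\mf l_c$ supported on nilpotent elements, and every $y\in\bar c$,
\[
J_M^G(X,\tilde\varphi,y)=\nu_X(\tilde\varphi).
\]
\end{proposition}
\begin{proof}
We first show that the left side does not depend on $y\in\bar c$. The group $P_c$ fixes $\bar c$, so by
\eqref{eq:equiv} we may average and assume $\varphi\in\cC_c$. Apply Lemma \ref{lem:var} with $C=P_c$. By
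\eqref{eq:const} and facts 2 and 3, the derivative along a segment is
\[
\sum_R\ \sum_{w\in\Sigma(M_R,c)}\epsilon_R(w)\,\frac{\vol(P_c)}{\vol(P_{wc}^{M_R})}\,
J_M^{M_R}\bigl(X,\widetilde{\Res{}^w\varphi},wy_s\bigr).
\]
Harish-Chandra restriction does not depend on the parabolic. So everything here except $\epsilon_R(w)$ depends only on
$M_R$. By \eqref{eq:opp} the terms for $R$ and $\bar R$ cancel.

For a nilpotent $x\in\mf l_c$ let $1_x$ be the characteristic function of the coset $x$, and put
$\theta_c(x)=J_M^G(X,1_x,y)/\vol(\mf u_c)$ with $y\in\bar c$. This collection is $G$-equivariant by
\eqref{eq:equiv}. If $c'\subseteq\bar c$, we may compute both $\theta_c$ and $\theta_{c'}$ at one point $y\in c'$.
Splitting a coset of $\mf u_c$ into cosets of $\mf u_{c'}$ then gives $\theta_c=\Res\theta_{c'}$. Thus
$\theta\in\cU$, and $\theta=[\nu_X]$ for some $\nu_X\in\cJ$ by Proposition \ref{prop:iso}.
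\end{proof}

\paragraph{Degrees of Homogeneity}
Let $S$ be the shift operator on complex sequences, and put $\Pi(z)=\prod_{e=0}^d(z-q^{-2e})$. Let $\cE_d$ be
the space of sequences $u$ such that $\Pi(S)^mu$ is eventually zero for some $m$. A finite sum
$\sum_ea_eq^{-2ne}$ lies in $\cE_d$ if and only if $a_e=0$ for all $e\notin\{0,\dots,d\}$.

Let $\mathcal S_d$ be the space of $f\in C_c^\infty(\g)$ whose support meets no orbit $\OO$ with $d(\OO)>d$. It is
stable under $G$ and under $\delta$. The following is a weak form of the germ expansion of weighted orbital integrals, and
we give a direct proof.

\begin{propos-placeholder}
\end{propos-placeholder}
\begin{proposition}\label{prop:deg}
If $f\in\mathcal S_d$ and $y\in\cB$, then the sequence
$u(f,y)=\bigl(J_M^G(\varpi^{2n}X,f,y)\bigr)_{n\ge0}$ lies in $\cE_d$.
\end{proposition}
\begin{proof}
We use induction on $\dim G$. Let $R=M_RN$ be a maximal parabolic subgroup containing $M$. For a nilpotent
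$Y\in\mf m_R$ and $Z\in\mf n$, the element $Y+Z$ is nilpotent and
\[
\dim G\cdot(Y+Z)\le\dim M_R\cdot Y+2\dim N .
\]
Hence $({}^wf)_R$ lies in the space $\mathcal S_d$ for $M_R$. By Lemma \ref{lem:var} and the induction
hypothesis, $\frac{d}{ds}u(f,y_s)\in\cE_d$ for each $s$. The terms of $u(f,y_s)$ are polynomials in $s$ of
bounded degree, so $u(f,y_1)-u(f,y_0)$ is a finite linear combination of such derivatives. Thus the class $\bar u(f)$ of
$u(f,y)$ modulo $\cE_d$ does not depend on $y$. If $M=G$ this is clear without induction.

By \eqref{eq:equiv} the map $\bar u$ is $G$-invariant on $\mathcal S_d$. It vanishes on any $f$ whose support avoids the
nilpotent cone, because $u(f,y)$ is then eventually zero. Composing $\bar u$ with any linear form therefore gives an invariant
distribution with nilpotent support on the open set $\g\setminus\bigcup_{d(\OO)>d}\OO$. Such a distribution is a linear
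combination of the $\mu_\OO$ with $d(\OO)\le d$, so it kills $\Pi(\delta)f$ by \eqref{eq:homog}. Hence
$\Pi(S)u(f,y)=u(\Pi(\delta)f,y)$ lies in $\cE_d$, and so does $u(f,y)$.
\end{proof}

\subsection{The Orthogonalisation Formula}

\paragraph{Cuspidal Families}
A function $f\in C_c^\infty(\g)$ is \emph{strongly cuspidal} if $f_Q=0$ for every proper parabolic subgroup $Q$ and
every choice of Levi factor. The following formula goes back to Arthur \cite{Ar}. See \cite{Wa95,Wa21} for Lie algebras, or
\cite[Chapter 5]{BP} for the version on the group, from which it follows by means of $\exp$.

\begin{theorem}[Arthur, Waldspurger]\label{thm:arthur}
Let $f$ be strongly cuspidal and supported in $\g_{0+}$. The iterated integral
\[
\Theta_f(h)=\int_{G/A_G}\int_\g({}^gf)(Y)\,h(Y)\,dY\,dg,\qquad h\in C_c^\infty(\g),
\]
converges. It defines an invariant distribution, represented by a function that is locally constant on the regular
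semisimple set. For $X$, $T$, $M$ as above and a special point $y_0$ lying in $\cB_M$,
\[
|D(X)|^{\frac12}\Theta_f(X)=C_T\,J_M^G(X,f,y_0),
\]
where $C_T$ depends only on $T$ and on the measures.
\end{theorem}

\begin{proposition}\label{prop:key}
Let $\varphi\in\cU^{(a_G)}$ be orthogonal to $\cU^{>d}$. Then $\varphi=\cF[\mu]$ for some $\mu\in\cJ^{\le d}$.
\end{proposition}
\begin{proof}
The family $\varphi$ is cuspidal on the minimal faces and zero on all other faces. Let $z$ run over representatives of the
$G$-orbits of minimal faces, and put
\[
f=\sum_z\vol(\Stab(z)/A_G)^{-1}\,\tilde\varphi_z .
\]
Each $\tilde\varphi_z$ is supported in $\g_{0+}$, and it is strongly cuspidal by fact 1 and \eqref{eq:const}. By
\eqref{eq:pair}, $\nu(f)$ is a fixed positive multiple of $\langle[\nu],\varphi\rangle$ for $\nu\in\cJ$. So
$\nu(f)=0$ for all $\nu\in\cJ^{>d}$.

We claim that $[\Theta_f]=\varphi$. Let $z$ be any minimal face and let $c\neq z$. The images of
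$\mf p_z\cap\mf p_c$ and $\mf p_z\cap\mf u_c$ in $\mf l_z$ are a proper parabolic subalgebra and its nilradical. So
the integral of $\tilde\varphi_z$ over a coset of $\mf u_c$ in $\mf p_c$ is zero. In computing $[\Theta_f]_c$, only
the $g$ with $gz=c$ therefore contribute, and they give $\varphi_c$.

The distribution $\hat\Theta_f$ is given by the same iterated integral with $\hat f$ in place of $f$, so it is
supported in $\g_0$. By Theorem \ref{thm:hom} there is $\mu\in\cJ$ with $\Theta_f=\hat\mu$ on $\g_{0+}$. Then
$\varphi=\cF[\mu]$. It remains to show that $\mu\in\cJ^{\le d}$.

By Proposition \ref{prop:iso} there are constants $b_\OO$ such that
$\nu(f)=\sum_{d(\OO)\le d}b_\OO\,\nu(f_\OO)$ for all $\nu\in\cJ$. Let $X$ be regular semisimple. By Lemma \ref{lem:var},
the weighted orbital integrals of a strongly cuspidal function do not depend on the base point. So we may
evaluate those of $\tilde\varphi_z$ at a point of $z$. Choose points $y_\OO\in c_\OO$. Two applications of Proposition
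\ref{prop:inv} give
\[
J_M^G(X,f,y_0)=\nu_X(f)=\sum_{d(\OO)\le d}b_\OO\,J_M^G(X,f_\OO,y_\OO).
\]
The functions $f_\OO$ on the right lie in $\mathcal S_d$ by (a), and the $b_\OO$ do not depend on $X$. Proposition
\ref{prop:deg} and Theorem \ref{thm:arthur} now show that the sequence $(|D|^{1/2}\hat\mu)(\varpi^{2n}X)$ lies in $\cE_d$.

Write $\mu=\sum_e\mu_e$, where $\mu_e$ involves only orbits with $d(\OO)=e$. By \eqref{eq:homog} we get
$\hat\mu_e(X)=0$ for $e>d$. This holds for every regular semisimple $X$, so $\mu_e=0$ for $e>d$.
\end{proof}

\paragraph{The Main Theorem}
For a subspace $V\subseteq\cU$ let $\ini V$ be the span of the lowest-level non-zero components of the elements of
$V$. It is a graded subspace of the same dimension as $V$. Put
\[
\cV_d=(\ini\cU^{>d})^\perp .
\]
This space is graded by level. Its definition involves only the finite Lie algebras $\mf l_c$, the dimensions of
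lifted orbits, and the chamber.

\begin{theorem}\label{thm:main}
For every $d$ we have $[\cJ^{\le d}]=\cV_d$. Consequently, among the families that satisfy \eqref{eq:lead}, the
family $[\mu_\OO]$ is
\begin{enumerate}
\item the only one that is orthogonal to $\ini\cU^{>d(\OO)}$;
\item the only one that minimises $(E_j)_j$ lexicographically;
\item the limit as $t\to0^+$ of the one that minimises $\sum_jt^jE_j$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $\theta\in\cV_d$ have level $j$, and let $M$ be a Levi subgroup with $a_M=j$. For $\eta\in\cU_M^{>d}$ the family
$i_M\eta$ lies in $\cU^{>d}$ by \eqref{eq:inddeg}, and it has no component of level less than $j$. So its component of
level $j$ lies in $\ini\cU^{>d}$. By Lemma \ref{lem:levi}(1),
\begin{equation}\label{eq:crit}
\langle\eta,r_M\theta\rangle=\langle i_M\eta,\theta\rangle=0\qquad\text{for all }\eta\in\cU_M^{>d}.
\end{equation}
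Proposition \ref{prop:key} for $M$ gives $r_M\theta=\cF[\mu_M]$ with $\mu_M\in\cJ_M^{\le d}$. By Lemma
\ref{lem:levi}(2) and \eqref{eq:inddeg},
\[
\theta=\sum_M|W_M|^{-1}\cF[i_M\mu_M]\in\cF[\cJ^{\le d}].
\]
Since $\dim\cV_d=\dim\cJ^{\le d}$, we conclude that $\cV_d=\cF[\cJ^{\le d}]$.

We now remove the Fourier transform. Consider the operator that equals $(-1)^j\cF$ on level $j$. By Proposition
\ref{prop:lusztig} it commutes with restriction to each geometric orbit in each $\mf l_c$. So it preserves $\cU^{>d}$, and
therefore $\cF$ preserves $\ini\cU^{>d}$. As $\cF$ is self-adjoint and invertible, $\cF\cV_d=\cV_d$. This proves the
first assertion.

Take $d=d(\OO)$. The families satisfying \eqref{eq:lead} form the affine space $[\mu_\OO]+\cU^{>d}$, and
$\cU=\cV_d\oplus\cU^{>d}$. This gives (1).

Let $v\in\cU^{>d}$ be non-zero, with lowest level $j$. Adding $v$ to $[\mu_\OO]$ does not change $E_i$ for $i<j$. By (1)
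it increases $E_j$ by $E_j(v)>0$. This gives (2).

Let $\tau_t$ act on level $j$ by $t^j$. The minimiser in (3) is the point where the affine space meets
$(\tau_t\,\cU^{>d})^\perp$. As $t\to0$, the subspace $\tau_t\,\cU^{>d}$ tends to $\ini\cU^{>d}$ in the Grassmannian. So
its orthogonal complement tends to $\cV_d$, which is transverse to $\cU^{>d}$. This gives (3).
\end{proof}

\section{Local Character Expansions}

\paragraph{Basic Notation}
Representations in this section are smooth and of finite length. For such a $\pi$, let $\theta_{\pi,c}(x)$ be the trace
of $\exp x$ on $\pi^{U_c}$, for nilpotent $x\in\mf l_c$. This is the family attached to the distribution
$\Theta_\pi\circ\exp$ on $\g_{0+}$. Put $\mathsf A_{\OO',\OO}=[\mu_\OO]_{c_{\OO'}}(x_{\OO'})$. The matrix $\mathsf A$ is
triangular and invertible, and it is computed by Theorem \ref{thm:main}.

\subsection{The Coefficients}

\paragraph{Characters}
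Let $n>0$ be an integer, let $c=c_\OO$, and let $X$ represent $x_\OO$. Write $m_n(\pi,\OO)$ for the multiplicity in $\pi$
of the character $\exp(\varpi^nY)\mapsto\chi(B(X,Y))$ of the Moy--Prasad subgroup $\exp(\varpi^n\mf p_c)$.

\begin{theorem}\label{thm:coeff}
If $\pi$ has depth $0$, then
\[
c_\OO(\pi)=\sum_{\OO'}(\mathsf A^{-1})_{\OO,\OO'}\,(\cF^{-1}\theta_{\pi,c_{\OO'}})(x_{\OO'}).
\]
If $\pi$ is arbitrary and $n$ is an even integer larger than its depth, then
\[
c_\OO(\pi)=q^{-\frac n2\dim\OO}\sum_{\OO'}(\mathsf A^{-1})_{\OO,\OO'}\,|\mf l_{c_{\OO'}}|^{\frac12}\,m_n(\pi,\OO').
\]
\end{theorem}
\begin{proof}
In depth $0$, Theorem \ref{thm:hom} and \eqref{eq:pair} give
\begin{equation}\label{eq:thetapi}
\theta_\pi=\sum_\OO c_\OO(\pi)\,\cF[\mu_\OO].
\end{equation}
Apply $\cF^{-1}$ and evaluate at the chosen pairs. In general \eqref{eq:lce} holds on $\varpi^n\mf p_c$. Averaging it against the inverse of the character
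above, and using homogeneity, gives
$m_n(\pi,\OO')=\sum_\OO c_\OO(\pi)\,q^{\frac n2\dim\OO}\mu_\OO(f_{\OO'})$.
\end{proof}

\paragraph{Jacquet Modules}

\begin{theorem}\label{thm:jacquet}
For every parabolic subgroup $MN$ we have $r_M[\cJ^{\le d}]\subseteq[\cJ_M^{\le d}]$. In particular, suppose that
$\pi$ has depth $0$ and that $c_\OO(\pi)=0$ whenever $\dim\OO<m$. Then $c_{\OO_M}(\pi_N)=0$ whenever
$\dim\OO_M<m-2\dim N$.
\end{theorem}
\begin{proof}
The proof of Theorem \ref{thm:main} shows that a family $\theta$ lies in $[\cJ^{\le d}]$ if and only if
$r_{M'}\theta^{(a_{M'})}$ is orthogonal to $\cU_{M'}^{>d}$ for every Levi subgroup $M'$; see \eqref{eq:crit}. By
transitivity of restriction this condition passes from $\theta$ to $r_M\theta$.

By \cite[Proposition 6.7]{MP} and transitivity of Jacquet functors, $r_M\theta_\pi=\theta_{\pi_N}$. The second
statement now follows from \eqref{eq:thetapi}, since $[\cJ^{\le d}]$ is stable under $\cF$.
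\end{proof}

\paragraph{Shalika Germs}
Let $\gamma\in\g$ be regular semisimple with centraliser $T$, and let
$\mu_\gamma(f)=\int_{T\backslash G}({}^gf)(\gamma)\,dg$. By Theorem \ref{thm:hom} there is a unique $S^G(\gamma)\in\cJ$ that
agrees with $\mu_\gamma$ on $\cD_r$ whenever $\gamma\in\g_r$. Its coordinates in the basis $(\mu_\OO)$ are the Shalika germs.
They do not change when a central element is added to $\gamma$. Replacing $\gamma$ by $a\gamma$ with $a\in k^\times$
replaces each $\mu_\OO$ by $|a|^{-\frac12\dim\OO}\mu_{a\OO}$.

Suppose that $T\neq G$ splits over $K$. After these two operations we may assume that $\gamma=\gamma_0+\gamma_1$, where
$\gamma_1\in\mf t_{0+}$, and where $\gamma_0\in\mf t_0$ is not central and has every root value either zero or a unit. Let
$H$ be the centraliser of $\gamma_0$.

\begin{proposition}\label{prop:shalika}
For $\varphi\in\cC_c$,
\[
\bigl([S^G(\gamma)]_c,\cF\varphi\bigr)=\sum_w\bigl([S^H(\gamma_1)]_{wc},\ {}^w\hat\varphi(\gamma_0+\cdot)\bigr),
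\]
where $w$ runs over $H\backslash\{w:wc\subseteq\cB_H\}/P_c$. Together with Theorem \ref{thm:main} this computes all the
Shalika germs of $\gamma$, by induction on $\dim G$.
\end{proposition}
\begin{proof}
This is the usual descent. The Fourier transform $f$ of $\tilde\varphi$ is the inflation of $\hat\varphi$ and lies in $\cD_0$.
So the left side is $\mu_\gamma(f)/\vol(P_c)$. By \cite[\S2.3]{KM}, $\gamma\in\mf p_{gc}$ implies $gc\subseteq\cB_H$. The
double coset $HwP_c$ contributes
\[
\vol(P_c)\vol(P_{wc}^H)^{-1}\mu^H_{\gamma_1}\bigl({}^wf(\gamma_0+\cdot)\bigr)
\]
to $\mu_\gamma(f)$. Since $\gamma_1$ has positive depth, $\mu^H_{\gamma_1}$ may be replaced here by $S^H(\gamma_1)$. This
proves the formula.

The formula determines the family $[S^G(\gamma)]$ from $[S^H(\gamma_1)]$. Theorem \ref{thm:main} converts between families
and coordinates in the basis $(\mu_\OO)$, and in that basis the rescaling is explicit.
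\end{proof}

\subsection{Split Groups}

\paragraph{A Formula in Terms of Weyl Groups}
Let $G$ be split of rank $\ell$, with extended affine Weyl group $\widetilde W$. For a face $c$ of the standard apartment,
let $W_c\subseteq\widetilde W$ be the Weyl group of $L_c$. Let $\cR$ be the space of collections $\phi=(\phi_c)$ of class
functions on the $W_c$ that are compatible with restriction and with $\widetilde W$-conjugation. We grade $\cR$ by the
dimension of the fixed space of $w\in W_c$ in the apartment. Call $w$ elliptic in $W_c$ if this dimension is $\dim c$, and put
\begin{equation}\label{eq:qform}
\langle\phi,\phi'\rangle_q=\sum_{c\subseteq\bar c_0}\frac{\vol(c)}{|W_c|}\sum_{w\text{ elliptic in }W_c}
\frac{\phi_c(w)\phi_c'(w)}{\det(q-\dot w)},
\end{equation}
where $\dot w$ is the linear part of $w$.

The Springer correspondence attaches to each irreducible character $E$ of $W_c$ a geometric nilpotent orbit of $\mf l_c$ and a
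local system. We normalise it so that the trivial character goes to the regular orbit. Let $\cL_c(E)$ be the nilpotent orbit over
$K$ that lifts the orbit of $E$. By the affine Bala--Carter theory of \cite[\S2.1]{Ok}, the set of orbits over $K$, their
dimensions and the maps $\cL_c$ depend only on the root datum. Let $\cR^{>d}$ be the space of $\phi$ such that no
$\phi_c$ involves an $E$ with $d(\cL_c(E))\le d$. For an orbit $\OO$ over $K$, let $\mu_\OO$ be the sum of the orbital
integrals of the $k$-rational orbits contained in it.

\begin{theorem}\label{thm:split}
Let $\OO$ be a nilpotent orbit over $K$, and let $d=d(\OO)$. There is a unique $\phi_\OO\in\cR$ such that
\begin{enumerate}
\item the coefficient in $\phi_{\OO,c}$ of a character $E$ with $d(\cL_c(E))\le d$ is $1$ if $\cL_c(E)=\OO$ and the local
system of $E$ is trivial, and is $0$ otherwise;
\item $\phi_\OO$ is orthogonal to $\ini\cR^{>d}$ for the form \eqref{eq:qform}.
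\end{enumerate}
Its values are rational functions of $q$ that depend only on the root datum and on $\OO$. For every face $c$,
\[
\mu_\OO(\mf p_c)=\frac{|L_c|_{p'}}{|W_c|}\sum_{w\in W_c}\frac{\phi_{\OO,c}(w)}{\det(q-\dot w)} .
\]
\end{theorem}
\begin{proof}
Let $\sQ_w$ be the Green functions of $L_c$, and put $\sQ(\phi)_c=|W_c|^{-1}\sum_w\phi_c(w)\sQ_w$. The $\sQ_w$ span the block of
$\cC_c$ that belongs to the ordinary Springer correspondence. Let $\pr$ be the projection onto this block. It is
self-adjoint, preserves levels, and commutes with $\Res$ and with restriction to geometric orbits. The map $\sQ$ is a graded
isomorphism from $\cR$ onto $\pr\cU$. By the orthogonality relations for Green functions \cite[\S7.6]{Ca}, it carries
\eqref{eq:qform} to a positive multiple of our inner product.

The function $|W_c|^{-1}\sum_wE(w)\sQ_w$ is supported on the closure of the orbit of $E$. For the various $E$ with a given
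orbit, the restrictions of these functions to that orbit are linearly independent. If the local system of $E$ is trivial, the
restriction is the constant $q^{\frac12(\dim\mf l_c^x-\ell)}$ \cite[\S24]{Lu86}. Lifting is strictly increasing on dimensions
along closure relations \cite[\S2.1]{Ok}. It follows that $\sQ(\cR^{>d})=\pr\cU^{>d}\subseteq\cU^{>d}$.

Define $\phi_\OO$ by $\pr[\mu_\OO]=q^{\ell/2}\sQ(\phi_\OO)$. Then (1) follows from \eqref{eq:lead}, and (2) follows from
Theorem \ref{thm:main}. The affine space defined by (1) and the space $\ini\cR^{>d}$ do not depend on $q$. For every real
$q>1$ the form \eqref{eq:qform} is positive definite, so no non-zero element of $\cR^{>d}$ is orthogonal to $\ini\cR^{>d}$. Thus
(2) is an invertible square linear system on that affine space. This gives uniqueness, and Cramer's rule gives rationality.

The characteristic function of the nilpotent cone of $\mf l_c$ is $\sQ(1)_c$. Hence
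$\mu_\OO(\mf p_c)=\vol(P_c)\,q^{\ell/2}(\sQ(\phi_\OO)_c,\sQ(1)_c)$, and $\vol(P_c)\,q^{\ell/2}=|L_c|_{p'}$.
\end{proof}

\paragraph{Example: \texorpdfstring{$G_2$}{G2}}
The three vertices of a chamber have types $G_2$, $A_2$ and $A_1\times\tilde A_1$. An element of $\cR$ is determined by
eight values. These are its values at the identity, at a long and a short reflection $s_l,s_s$, at the rotations
$g_6,g_3,g_2$ of orders $6,3,2$ about the first vertex, and at the rotations $a_3,a_2$ about the other two. The last five
elements have level $0$. Write $\Phi_i$ for the cyclotomic polynomials in $q$. The table gives $\phi_\OO$ for the three
smallest orbits, and the weight of each class of level $0$ in \eqref{eq:qform}.
\[
\begin{array}{c|ccc|ccccc}
 &1&s_l&s_s&g_6&g_3&g_2&a_3&a_2\\ \hline
\phi_0&1&-1&-1&1&1&1&1&1\\
\phi_{A_1}&2&0&-2&0&2&0&-1&0\\
\phi_{\tilde A_1}&3&-1&-1&0&0&3&0&-1\\ \hline
\text{weight}&&&&\frac1{6\Phi_6}&\frac1{6\Phi_3}&\frac1{12\Phi_2^2}&\frac1{3\Phi_3}&\frac1{4\Phi_2^2}
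\end{array}
\]
The components of level $0$ of these rows are mutually orthogonal. Their squared norms are
$\Phi_5/(\Phi_2^2\Phi_3\Phi_6)$, $1/\Phi_3$ and $1/\Phi_2^2$.

Let $\OO_3$ and $\OO_2$ be the forms of the subregular orbit over $K$ that lift the regular orbits at the second and third
vertices. Condition (1) of Theorem \ref{thm:split} is satisfied by $3\cdot1_{a_3}$ and $4\cdot1_{a_2}$ respectively, where
$1_w$ is the characteristic function of the class of $w$. Orthogonalising gives
\[
\phi_{\OO_3}=3\cdot1_{a_3}+\phi_{A_1}-\frac{\Phi_2^2\Phi_6}{\Phi_5}\phi_0,\qquad
\phi_{\OO_2}=4\cdot1_{a_2}+\phi_{\tilde A_1}-\frac{\Phi_3\Phi_6}{\Phi_5}\phi_0 .
\]
At the hyperspecial vertex we obtain
\[
\mu_{\OO_3}(\g(\mf o))=\Phi_2\Phi_3\Phi_6\cdot\frac{q^2}{\Phi_5},\qquad
\mu_{\OO_2}(\g(\mf o))=\Phi_2\Phi_3\Phi_6\cdot\frac{q^3+q}{\Phi_5}.
\]
These two values can be checked independently. The subregular orbit is the Richardson orbit of the Heisenberg parabolic, whose flag
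variety has $\Phi_2\Phi_3\Phi_6$ points. So the second factors must be the densities of the binary cubic forms over $\mf o$
that are totally ramified and partially ramified, respectively. They agree with the values given by the local zeta integrals of
\cite{DW}.

Now let $\pi$ be any representation of depth $0$, and write $\pr\theta_\pi=\sQ(\psi)$. By Theorem \ref{thm:main}, orbits of
different dimensions have orthogonal components of level $0$. Each of the three smallest orbits is a single $k$-orbit, and its
family lies in $\pr\cU$. Moreover $\cF\sQ(\phi)=q^{-\ell/2}\sQ(\sgn\cdot\,\phi)$. Pairing \eqref{eq:thetapi} in level $0$ with
the rows of the table gives
\[
c_{A_1}(\pi)=\frac{\psi(g_3)-\psi(a_3)}3,\qquad c_{\tilde A_1}(\pi)=\frac{\psi(g_2)-\psi(a_2)}4,
\]
\[
c_0(\pi)=\frac{\Phi_2^2\Phi_3\Phi_6}{\Phi_5}\left(\frac{\psi(g_6)}{6\Phi_6}+\frac{\psi(g_3)+2\psi(a_3)}{6\Phi_3}
+\frac{\psi(g_2)+3\psi(a_2)}{12\Phi_2^2}\right).
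\]
Take for $\pi$ the spherical Arthur representation with parameter $G_2(a_1)$. By \cite[\S3.2]{Ok}, its geometric wavefront set is
subregular, and its parahoric restrictions correspond to the sum of the trivial and reflection representations of the
Weyl group. From the unipotent characters in \cite[Chapter 13]{Ca}, the values of $\psi$ at $g_6,g_3,g_2,a_3,a_2$ are
$0,1,1,0,-1$. So the part of its local character expansion below the wavefront set is
\[
\frac12\,\hat\mu_{\tilde A_1}+\frac13\,\hat\mu_{A_1}+\frac{q\,\Phi_6}{6\,\Phi_5}\,\hat\mu_0 .
\]

\begin{thebibliography}{CMBO}

\bibitem[Ar]{Ar} J.~Arthur, \emph{The characters of supercuspidal representations as weighted orbital integrals},
Proc. Indian Acad. Sci. Math. Sci. 97 (1987).

\bibitem[As]{As} M.~Assem, \emph{Unipotent orbital integrals of spherical functions on $p$-adic $4\times4$ symplectic
groups}, J. reine angew. Math. 437 (1993).

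\bibitem[AC]{AC} H.~Atobe and D.~Ciubotaru, \emph{Endoscopic transfer and the wavefront upper bound conjecture},
arXiv:2602.22504.

\bibitem[BM]{BM} D.~Barbasch and A.~Moy, \emph{Local character expansions}, Ann. Sci. \'Ec. Norm. Sup\'er. 30 (1997).

\bibitem[BP]{BP} R.~Beuzart-Plessis, \emph{A local trace formula for the Gan--Gross--Prasad conjecture for unitary groups:
the archimedean case}, Ast\'erisque 418 (2020). Chapter 5 treats all local fields of characteristic $0$.

\bibitem[Ca]{Ca} R.~W.~Carter, \emph{Finite groups of Lie type}, Wiley, 1985.

\bibitem[CMBO]{CMO} D.~Ciubotaru, L.~Mason-Brown and E.~Okada, \emph{Wavefront sets of unipotent representations of reductive
$p$-adic groups I}, arXiv:2112.14354.

\bibitem[CO]{CO} D.~Ciubotaru and E.~Opdam, \emph{Formal degrees of unipotent discrete series representations and the exotic
Fourier transform}, Proc. Lond. Math. Soc. 110 (2015).

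\bibitem[DW]{DW} B.~Datskovsky and D.~Wright, \emph{The adelic zeta function associated to the space of binary cubic forms II:
local theory}, J. reine angew. Math. 367 (1986).

\bibitem[De1]{DeBh} S.~DeBacker, \emph{Homogeneity results for invariant distributions of a reductive $p$-adic group},
Ann. Sci. \'Ec. Norm. Sup\'er. 35 (2002).

\bibitem[De2]{DeBp} S.~DeBacker, \emph{Parametrizing nilpotent orbits via Bruhat--Tits theory}, Ann. of Math. 156 (2002).

\bibitem[DLM]{DLM} F.~Digne, G.~Lehrer and J.~Michel, \emph{The space of unipotently supported class functions on a finite
reductive group}, J. Algebra 260 (2003).

\bibitem[Gu]{Gu} M.~Gurevich, \emph{A triangular system for local character expansions of Iwahori-spherical representations of
general linear groups}, C. R. Math. Acad. Sci. Paris 361 (2023).

\bibitem[HC]{HC} Harish-Chandra, \emph{Admissible invariant distributions on reductive $p$-adic groups}, notes by S.~DeBacker and
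P.~Sally, Amer. Math. Soc., 1999.

\bibitem[Ho]{Ho} R.~Howe, \emph{The Fourier transform and germs of characters (case of $GL_n$ over a $p$-adic field)},
Math. Ann. 208 (1974).

\bibitem[KP]{KP} T.~Kaletha and G.~Prasad, \emph{Bruhat--Tits theory: a new approach}, Cambridge Univ. Press, 2023.

\bibitem[KM]{KM} J.-L.~Kim and F.~Murnaghan, \emph{Character expansions and unrefined minimal $K$-types},
Amer. J. Math. 125 (2003).

\bibitem[KT]{KT} O.~Kivinen and C.-C.~Tsai, \emph{Shalika germs for tamely ramified elements in $GL_n$}, arXiv:2209.02509.

\bibitem[Lu1]{Lu86} G.~Lusztig, \emph{Character sheaves V}, Adv. Math. 61 (1986).

\bibitem[Lu2]{Lu92} G.~Lusztig, \emph{A unipotent support for irreducible representations}, Adv. Math. 94 (1992).

\bibitem[Me]{Me} A.~Mellit, \emph{Poincar\'e polynomials of character varieties, Macdonald polynomials and affine Springer
fibers}, Ann. of Math. 192 (2020).

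\bibitem[MW]{MW} C.~M\oe glin and J.-L.~Waldspurger, \emph{Mod\`eles de Whittaker d\'eg\'en\'er\'es pour des groupes
$p$-adiques}, Math. Z. 196 (1987).

\bibitem[MP]{MP} A.~Moy and G.~Prasad, \emph{Jacquet functors and unrefined minimal $K$-types}, Comment. Math. Helv. 71 (1996).

\bibitem[Mu]{Mu} F.~Murnaghan, \emph{Local character expansions of admissible representations of $p$-adic general linear
groups}, J. reine angew. Math. 554 (2003).

\bibitem[Ok]{Ok} E.~T.~Okada, \emph{The wavefront set over a maximal unramified field extension}, arXiv:2107.10591.

\bibitem[Re]{Re} M.~Reeder, \emph{Formal degrees and $L$-packets of unipotent discrete series representations of exceptional
$p$-adic groups}, J. reine angew. Math. 520 (2000).

\bibitem[Ts]{Ts} C.-C.~Tsai, \emph{Inductive structure of Shalika germs and affine Springer fibers}, arXiv:1512.00445.

\bibitem[Wa1]{Wa95} J.-L.~Waldspurger, \emph{Une formule des traces locale pour les alg\`ebres de Lie $p$-adiques},
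J. reine angew. Math. 465 (1995).

\bibitem[Wa2]{Wa01} J.-L.~Waldspurger, \emph{Int\'egrales orbitales nilpotentes et endoscopie pour les groupes classiques non
ramifi\'es}, Ast\'erisque 269 (2001).

\bibitem[Wa3]{Wa21} J.-L.~Waldspurger, \emph{Repr\'esentations et quasi-caract\`eres de niveau $0$; endoscopie},
J. \'Ec. polytech. Math. 8 (2021).

\end{thebibliography}
\end{document}
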